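# Rigidity of endomorphisms of $\mathbf P^k$ from the class of their Green measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f,g$ be endomorphisms of $\mathbf P^k$ and let $\sigma$ be a local holomorphic map. We show that the Green measure of $f$ and the pull-back by $\sigma$ of that of $g$ are mutually singular, unless $\sigma$ is a branch of a preperiodic algebraic correspondence or $f$ is equivariant, on a finite cover, for the action of a semi-abelian variety. The latter maps are exactly those whose Green measure is non-singular along a holomorphic flow. For every other $f$, the Green measure is singular to all invariant probability measures of all unrelated endomorphisms. The main step turns approximate symmetries of the Green measure into exact symmetries of the Green current.

**AMS classification:** 32H50, 32U40, 37F80.

## 1. Introduction and results

An endomorphism $f$ of $\mathbf P^k$ of degree $d\ge2$ has a Green current $T_f=\lim d^{-n}f^{n*}\omega$, where $\omega$ is the Fubini–Study form, and a Green measure $\mu_f=T_f^k$. By work of Fornæss–Sibony and Briend–Duval, $\mu_f$ is mixing, has positive Lyapunov exponents, and is the unique measure of maximal entropy (see [DS3]).

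How much of $f$ can be recovered from the null sets of $\mu_f$ in a small open set? Zdunik [Zd] for $k=1$, and Berteloot and Dupont [BeD] for all $k$, settled the case of the Lebesgue class: if $\mu_f$ is absolutely continuous, then $f$ is a Lattès map. We prove that, outside one explicit family, the local measure class of $\mu_f$ determines $f$ up to algebraic correspondence. We write $\nu\not\perp\nu'$ when two measures are not mutually singular.

**Theorem 1.** *Let $f,g$ be endomorphisms of $\mathbf P^k$ of degrees $d,d_g\ge2$, with $f$ not special. Let $\sigma:U\to\mathbf P^k$ be holomorphic on a connected open set $U\subset\mathbf P^k$, and assume that $\sigma^*\mu_g\not\perp\mu_f$. Then $d^a=d_g^b$ for some $a,b\ge1$, and the graph of $\sigma$ lies in an irreducible algebraic variety of dimension $k$ which is preperiodic under $(f^a,g^b)$. Moreover, $\sigma^*\mu_g$ is a constant multiple of $\mu_f$ on $U$.*

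Here $f$ is called *special* if some iterate fits in a commutative diagram
$$\begin{array}{ccc}X&\xrightarrow{\ f'\ }&X\\ {\scriptstyle\pi}\downarrow&&\downarrow{\scriptstyle\pi}\\ \mathbf P^k&\xrightarrow{\ f^n\ }&\mathbf P^k\end{array}\qquad\text{with}\qquad f'(t\cdot x)=\alpha(t)\cdot f'(x)\quad(t\in G),$$
where $X$ is a normal projective variety, $\pi$ is finite and surjective, $G$ is a semi-abelian variety of positive dimension acting faithfully on $X$, and $\alpha$ is an endomorphism of $G$. For $k=1$ these are the Lattès, Chebyshev and power maps. In higher dimension they include Lattès maps and homogeneous polynomial maps. The next result characterizes them by their Green measure, and implies that none of them can be allowed in Theorem 1 (Remark 1).

**Theorem 2.** *The following properties are equivalent.*

1. *The endomorphism $f$ is special.*
2. *On some connected open set charged by $\mu_f$, the real flow of a nonzero holomorphic vector field preserves $\mu_f$.*
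3. *On some connected open set, uncountably many holomorphic maps $\gamma$ satisfy $\gamma^*\mu_f\not\perp\mu_f$.*

Property 3 holds as soon as $\mu_f$ has absolutely continuous conditional measures along the real orbits of one holomorphic vector field. Absolute continuity in a single direction thus already forces an algebraic group action.

Since Theorem 1 needs no information on densities, it applies to arbitrary invariant measures.

**Corollary 1.** *Let $f,g$ be as in Theorem 1. The following properties are equivalent.*

1. *Some $g$-invariant probability measure $\nu$ satisfies $\nu\not\perp\mu_f$.*
2. *$\mu_f=\mu_g$.*
3. *The diagonal is preperiodic under $(f^a,g^b)$ for some $a,b\ge1$ with $d^a=d_g^b$.*

It also gives a dynamical Manin–Mumford and Bogomolov theorem for correspondences, due to Ghioca, Nguyen and Ye [GNY] when $k=1$.

**Corollary 2.** *Let $f,g$ be as in Theorem 1 and defined over $\overline{\mathbf Q}$. Let $Z\subset\mathbf P^k\times\mathbf P^k$ be irreducible of dimension $k$ and dominate both factors. Suppose that, for every $\epsilon>0$, the algebraic points with $\hat h_f(x)+\hat h_g(y)<\epsilon$ are Zariski dense in $Z$. Then $Z$ is preperiodic under some $(f^a,g^b)$.*

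In dimension one, rational maps with equal Green measures were described by Levin and Przytycki [Le, LP]. Local versions are due to Dujardin, Favre and Gauthier [DFG] and to Ji and Xie [JX]. The theorem of [JX] allows more general invariant measures. It assumes that $\sigma$ matches the Julia sets, and that the Green measures are proportional when these sets are smooth. In higher dimension, Y. Zhang [ZhY] studied the global equality $\mu_f=\mu_g$ for regular polynomial maps, and obtained the equivalence of 2 and 3 in Corollary 1 for such maps of $\mathbf C^2$, with explicit exceptions. Bianchi and He [BH] point out that extending their joining rigidity theorem to $\mathbf P^k$ calls for a compactness result and a local-to-global theorem.

The main difficulty is the one met in [BeD]. Normality is governed by the current $T_f$, whereas the hypothesis concerns only $T_f^k$. A map can preserve this measure without preserving the current, as any local volume-preserving map does for a Lattès example.

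The proof is organized as follows. *Section 3* establishes a renormalization result which holds for all endomorphisms.

**Theorem 3.** *Let $f,g$ be arbitrary and $\sigma^*\mu_g\not\perp\mu_f$. There exist a ball $B$ charged by $\mu_f$ with $3B\Subset U$, a constant $c_1>0$, integers $m(n)$ with $d_g^{m(n)}\asymp d^n$ and, for large $n$, sets $\mathcal H_n$ of at least $c_1d^{kn}$ inverse branches $3B\to B$ of $f^n$, with the following property. Every sequence*
$$\psi_j=g^{m(n_j)}\circ\sigma\circ h_j,\qquad h_j\in\mathcal H_{n_j},\quad n_j\to\infty,$$
*has a subsequence which converges locally uniformly on $B$, and along which $\psi_j^*\mu_g\to c\mu_f$ in total variation on $B$, for some $c>0$. Moreover, the Lyapunov exponents satisfy $\lambda_i(f)/\log d=\lambda_i(g)/\log d_g$ for all $i$.*

If there are infinitely many renormalized maps, *Section 4* produces a vector field preserving $\mu_f$. *Section 5* deduces from it a vector field preserving $T_f$, using the concavity and stability of the Monge–Ampère operator. If there are only finitely many, *Section 6* shows that $\sigma$ is algebraic. *Section 7* proves that $f$ is special whenever a vector field preserves $T_f$. It uses the periods of a Poincaré map, as did Berteloot–Loeb [BL] and Dinh–Sibony [DS1]. *Section 8* concludes, and two lemmas are proved in the appendix.

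## 2. Preliminaries

### 2.1 Notation and tools

• We write $T,\mu$ for $T_f,\mu_f$, and $J$ for the support of $\mu$. The mass of a current $S$ on $E$ is $\|S\|_E$. The potentials of $T$ are continuous and those of $d^{-n}f^{n*}\omega$ are uniformly bounded. The measure $\mu$ does not charge pluripolar sets, so no open piece of $J$ lies in a proper analytic set. We use Bedford–Taylor theory and the Chern–Levine–Nirenberg (CLN) inequalities freely.

• For a holomorphic map $\psi$ between $k$-dimensional manifolds, $\psi^*\mu_g$ means $(\psi^*T_g)^k$. This is the usual pull-back off the critical set. It vanishes if $\psi$ is degenerate, and it depends continuously on $\psi$.

• A holomorphic vector field $\xi$, with flow $e^{t\xi}$, *preserves* a current $S$ if its real flow does, that is, if the Lie derivative $\mathcal L_\xi S$ vanishes. Such fields form a real Lie algebra, closed under locally uniform limits. If $\gamma_j^*S=S$, $\epsilon_j\to0^+$ and $(\gamma_j-\mathrm{id})/\epsilon_j\to\xi$, then $\xi$ preserves $S$.

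• We use three known theorems.

**Theorem A** (Dinew [Di]). *If $S_1,\dots,S_k$ are positive closed $(1,1)$-currents with bounded local potentials and $S_i^k\ge\nu\ge0$ for all $i$, then $S_1\wedge\dots\wedge S_k\ge\nu$.*

For continuous psh functions, the inequality $(dd^cu)^k\ge\nu$ is therefore stable under convex combinations. It is also stable under maxima and uniform limits.

**Theorem B** (Guedj–Zeriahi [GZ, Prop. A]). *Let $S_j$ be positive closed $(1,1)$-currents of mass one on $\mathbf P^k$, each with bounded potentials. If $S_j^k\to\mu$ in total variation, then $S_j\to T$.*

**Theorem C** (Guedj [Gu], Dinh–Sibony [DS2]). *Let $F$ be a rational self-map of a projective manifold whose topological degree exceeds its other dynamical degrees. The normalized pull-backs by $F^n$ of any smooth probability measure, and of any point outside a pluripolar set, converge to one and the same measure $\mu_F$.*

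This applies when $\pi\circ F=f\circ\pi$ for a generically finite surjective morphism $\pi$ onto $\mathbf P^k$, since $F$ and $f$ then have the same dynamical degrees. Pulling back $\pi^*\omega^k$ gives $\mu_F=\pi^*\mu/\deg\pi$.

• The next lemma is a variant of the normality criterion of Fornæss–Sibony and Ueda.

**Lemma 1.** *Let $\psi_j$ be holomorphic maps from a complex manifold to $\mathbf P^k$. If $\psi_j^*T_g\to S$ and all Lelong numbers of $S$ are less than $1$, then $(\psi_j)$ is normal.*

*Proof.* Let $\mathsf G=\log\|\cdot\|+O(1)$ be the Green function of $g$ on $\mathbf C^{k+1}$. On a small ball, choose psh potentials $s_j\to s$ in $L^1_{loc}$, and lifts $\Psi_j$ of $\psi_j$ with $\mathsf G\circ\Psi_j=s_j$. The $\Psi_j$ are locally bounded, and any limit $\Psi$ satisfies $\mathsf G\circ\Psi=s$. At a zero of $\Psi$, the Lelong number of $s$ would be at least $1$. So $\Psi$ does not vanish. ∎

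### 2.2 Inverse branches

Let $B$ be the unit ball of an affine chart and $rB$ the concentric ball of radius $r$.

An inverse branch $h:3B\to\mathbf P^k$ of $f^n$ has *order* $n(h)=n$. It is *admissible* if each $h_i=f^{n-i}\circ h$, $1\le i\le n$, satisfies
$$h_i(B)\cap B=\emptyset\qquad\text{or}\qquad\big(h_i(3B)\subset B\ \text{ and }\ \mathrm{Lip}\,h_i\le\tfrac12\big).$$
Let $\mathcal W_n$ be the set of admissible branches of order $n\ge1$ with $h(B)\subset B$, and let $\mathcal W=\bigcup\mathcal W_n$.

A *history* is a sequence $\mathbf h=(h_n)$ of admissible branches with $n(h_n)=n$ and $f\circ h_{n+1}=h_n$. Histories form a compact set $\Sigma$ of ends of the tree of preimages of the centre of $B$. Let $P$ be the restriction to $\Sigma$ of the uniform measure on these ends. For compact $Y\subset\Sigma$,
$$P(Y)=\lim_n\downarrow d^{-kn}\#Y_n,\qquad Y_n=\{h_n:\mathbf h\in Y\}.$$
For $h\in\mathcal W$, we denote by $\mathbf hh$ the history containing the branches $h_n\circ h$.

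**Lemma 2.** *Let $U$ be open and $A\subset U$ with $\mu(A)>0$. One can choose $B$ with $3B\Subset U$, $\mu(A\cap B)>0$ and $\kappa:=P(\Sigma)>0$. Then:*

1. *$\mathcal W$ is the free semigroup on a countable set $\mathcal A$. The sets $a(B)$, $a\in\mathcal A$, are disjoint and cover almost all of $B$. The numbers $p_a=d^{-kn(a)}$ satisfy $\sum p_a=1$ and $\sum n(a)p_a<\infty$.*
2. *For $A'\subset B$, we have $\mu\big(A'\cap\bigcup_{h\in\mathcal W_n}h(B)\big)\to\kappa\mu(B)\mu(A')$.*
3. *$P(Yh)=d^{-kn(h)}P(Y)$ for $h\in\mathcal W$. Almost every history is uniquely an infinite word $\cdots a_{-2}a_{-1}$, whose letters are independent with law $(p_a)$ under $P/\kappa$. Almost surely, $\operatorname{diam}h_n(3B)\to0$.*

The proof is in the appendix. We also need two estimates. The sets $h(2B)$, $h\in\mathcal W_n$, are disjoint. Hence, for a positive closed $(1,1)$-current $S$, CLN gives
$$\sum_{h\in\mathcal W_n}\|h^*S\|_{2B}\le\int_BS\wedge(f^{n*}\omega)^{k-1}\le Cd^{(k-1)n}\|S\|_{\frac32B}.\tag{1}$$
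Since $f$ is Lipschitz, there is $L\ge2$ such that, for $h\in\mathcal W$, $z\in2B$ and $\epsilon\le1$,
$$\|(Dh)^{-1}\|\le L^{n(h)},\qquad h\big(B(z,\epsilon)\big)\supset B\big(h(z),\epsilon L^{-n(h)}\big).\tag{2}$$

## 3. A renormalization process

Estimate (1) will give normality. The density of $\sigma^*\mu_g$ will keep the limits from degenerating.

*Proof of Theorem 3.* Write $\nu=\sigma^*\mu_g=\varphi\mu+\nu_s$ with $\nu_s\perp\mu$, and apply Lemma 2 to $\{\varphi>0\}$. For $h\in\mathcal W_n$ and $x\in h(B)$,
$$\|d^{kn}h^*\nu-\varphi(x)\mu\|_B=\mu(B)\,\frac{|\nu-\varphi(x)\mu|(h(B))}{\mu(h(B))}.\tag{3}$$
The sets $w(B)$, $w\in\mathcal A^t$, form nested partitions of almost all of $B$, with diameters tending to $0$. By the differentiation theorem for such partitions, (3) tends to $0$ as $n\to\infty$, for almost every $x$. By Egorov's theorem, the convergence is uniform on a set $A\subset B$ of positive measure on which $\log\varphi$ is bounded.

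By Lemma 2(2), there is $c_1>0$ such that, for large $n$, at least $2c_1d^{kn}$ branches $h\in\mathcal W_n$ satisfy $h(B)\cap A\ne\emptyset$. By (1), at least half of them also satisfy $\|h^*\sigma^*T_g\|_{2B}\le C_1d^{-n}$, for a suitable $C_1$. These form $\mathcal H_n$.

Let $m(n)$ be the largest integer with $d_g^{m(n)}\le\epsilon d^n$, and put $\psi_h=g^{m(n)}\circ\sigma\circ h$. Then $\|\psi_h^*T_g\|_{2B}\le C_1\epsilon$. We fix $\epsilon$ so small that every limit of these currents has Lelong numbers less than $1$ on $B$. Lemma 1 gives normality. Since $\psi_h^*\mu_g=d_g^{km(n)}h^*\nu$, the convergence in total variation follows from (3). In particular, every limit $\psi$ satisfies $\psi^*\mu_g=c\mu$ and is nondegenerate.

It follows that, for large $C$ and $n$, we have $\|D\psi_h^{\pm1}\|\le C$ and $\varphi\circ h>0$ on at least half of $B$, in $\mu$-measure. So there is a set of positive measure of points $x$ with $\varphi(x)>0$ at which
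$$Dg^{m(n)}(\sigma x)\circ D\sigma(x)\circ Df^n(x)^{-1}$$
and its inverse are bounded for infinitely many $n$. We may choose such an $x$ typical for $\mu$, with $\sigma(x)$ typical for $\mu_g$. Comparing singular values gives the relation between the exponents. ∎

## 4. From approximate symmetries to a flow

**Proposition 1.** *Let $U$ be a connected open set meeting $J$. Suppose that holomorphic maps $\gamma_j\neq\mathrm{id}$ converge locally uniformly to $\mathrm{id}$ on $U$, and that $\|\gamma_j^*\mu-\mu\|_U\to0$. Then a nonzero holomorphic vector field preserves $\mu$ on a ball meeting $J$.*

As in Levin's argument [Le], we magnify $\gamma_j$ until it is at distance about $\epsilon$ from the identity. The error $\|\gamma_j^*\mu-\mu\|$ may be much larger than $|\gamma_j-\mathrm{id}|$, so we cannot do this at a periodic point. We use a random orbit and a stopping time instead, in the spirit of the drift arguments of Ratner and Benoist–Quint.

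*Proof.* Take $B$ from Lemma 2 and fix $\epsilon\in(0,1)$. Let $\gamma=\gamma_j$, with $j$ so large that $|\gamma-\mathrm{id}|\le\epsilon$ on $2B$. The constants below depend on neither $\epsilon$ nor $j$.

Call a word $w$, possibly empty, *tame* if $\gamma(w(2B))\subset w(3B)$ and $\gamma_w=w^{-1}\circ\gamma\circ w$ satisfies $|\gamma_w-\mathrm{id}|\le\epsilon$ on $2B$. In that case put $D(w)=\sup_B|\gamma_w-\mathrm{id}|>0$. By (2),
$$w\text{ tame and }D(w)<\epsilon L^{-n(a)}\quad\Longrightarrow\quad wa\text{ tame}.\tag{4}$$
The function $\log(|\gamma_w-\mathrm{id}|/\epsilon)$ is psh and nonpositive on $2B$. Compactness of normalized psh functions and CLN give
$$\int_B\log\frac{\epsilon}{|\gamma_w-\mathrm{id}|}\,d\mu\le C\log\frac{\epsilon}{D(w)}.\tag{5}$$

Choose $x$ at random with law $\mu_B=\mu|_B/\mu(B)$. Write $x=w_t(x_t)$ with $w_t=a_1\cdots a_t$. The letters are independent with law $(p_a)$, and $x_t$ has conditional law $\mu_B$ given $w_t$. Let $\tau$ be the first $t$ for which $w_t$ is not tame.

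Each letter is $\frac12$-Lipschitz, so $|\gamma_{w_t}(x_t)-x_t|$ at least doubles at each step before $\tau$. By (5), on the event $t<\tau$,
$$\mathbf E[\tau-t\mid w_t]\le1+C\log(\epsilon/D(w_t)).$$
In particular, $\tau$ is almost surely finite. Apply this bound at the first $t<\tau$ with $D(w_t)\ge\epsilon L^{-n}$. It shows that the expected number of such times is at most $C'n$. By (4) and independence,
$$\mathrm{Prob}(a_\tau=a)\le C'n(a)p_a.$$
By Lemma 2(1), there is a fixed $n_0$ with $\mathrm{Prob}(n(a_\tau)>n_0)\le1/3$.

Let $\eta=|\gamma^*\mu-\mu|$. The sequence $d^{kn(w_t)}\eta(w_t(B))$ is a nonnegative supermartingale. With probability at least $2/3$, it never exceeds $3\eta(B)$. For $t<\tau$ it equals $\|\gamma_{w_t}^*\mu-\mu\|_B$. Taking $w=w_{\tau-1}$ and using (4), we find a tame word with
$$D(w)\ge\epsilon L^{-n_0},\qquad\|\gamma_w^*\mu-\mu\|_B\le3\eta(B).$$

Let $j\to\infty$. Montel's theorem gives a map $\gamma^\epsilon$ on $2B$ such that $(\gamma^\epsilon)^*\mu=\mu$ on $B$ and
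$$\sup_{2B}|\gamma^\epsilon-\mathrm{id}|\le\epsilon,\qquad\sup_B|\gamma^\epsilon-\mathrm{id}|\ge\epsilon L^{-n_0}.$$
Any limit of $(\gamma^\epsilon-\mathrm{id})/\epsilon$ as $\epsilon\to0$ is nonzero and preserves $\mu$ on $B$. ∎

## 5. From the measure to the current

**Proposition 2.** *If a nonzero holomorphic vector field preserves $\mu$ on a connected open set meeting $J$, then the same holds for $T$, possibly with another field and another open set.*

The plan is to average $T$ along symmetries of $\mu$. The average is a subsolution of $S^k=\mu$, and is almost invariant at small scales. We glue it to $T$ and push it forward by $f^n$. Theorem B forces the result to stay close to $T$, which thereby inherits the invariance.

*Proof.* Choose $B$ by Lemma 2 so that the given field is defined and has no zero on $3B$.

**Step 1: the most expanded fields.** Let $H\ne0$ be the real Hilbert space of square integrable holomorphic fields on $2B$ which preserve $\mu$. The operators $a^*:H\to H$, $a\in\mathcal A$, are compact and injective. They satisfy $\|a^*\|\le CL^{n(a)}$, so $\log^+\|a^*\|$ is integrable. The top exponent $\lambda$ of their random products is at least $\log2$, as one sees on the given field.

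We apply the multiplicative ergodic theorem for compact injective operators (Ruelle, Mañé; see [LL]). For almost every $\mathbf h=\cdots a_{-2}a_{-1}$, the first Oseledets space
$$E(\mathbf h)=\Big\{\eta:\ \eta=(a_{-t}\cdots a_{-1})^*\eta_t\text{ for all }t,\ \ \eta_t\in H,\ \ \limsup\tfrac1t\log\|\eta_t\|\le-\lambda\Big\}$$
has finite, positive, constant dimension. It depends measurably on $\mathbf h$, and $h^*E(\mathbf h)=E(\mathbf hh)$.

The fields in $E(\mathbf h)$ commute. Indeed, since $n(a_{-t})=o(t)$, the bracket
$$[\eta,\eta']=(a_{-t+1}\cdots a_{-1})^*\,a_{-t}^*[\eta_t,\eta_t']$$
has norm at most $e^{\lambda t-2\lambda t+o(t)}$.

By separability, there is a unit vector $\eta_0\in H$ such that $\operatorname{dist}(\eta_0,E(\mathbf h))<\epsilon$ with positive probability, for every $\epsilon>0$. We shall prove that $\eta_0$ preserves $T$ on an open set meeting $J$.

**Step 2: local positivity of $T^{k-1}$.** Write $T=dd^cu$ on $3B$. Let $\hat u\ge u$ be the maximal psh function on $B$, continuous on $\overline B$, which equals $u$ on $\partial B$. Since $\mu(B)>0$, we have $\hat u\ne u$. Put
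$$v=\hat u+c|z|^2-c',\qquad0<c<c'<\max(\hat u-u),$$
with $c'$ chosen so that $\mu\{u=v\}=0$. Then $v<u$ on $\partial B$, and $W=\{u<v\}$ is nonempty. The comparison principle gives $\mu(W)\ge\int_W(dd^cv)^k>0$. For every positive closed $(1,1)$-current $S$ on $B$, it also gives
$$\|S\|_W\le C\int_WS\wedge(dd^cv)^{k-1}\le C\int_WS\wedge T^{k-1}.\tag{6}$$

**Step 3: averaging and gluing.** Fix a small $\epsilon>0$. Choose $\tau>0$ so small that $\mu\{|v-u|\le2\tau\}<\epsilon$ and that $W^+=\{v-u\ge-\tau\}$ is compact in $B$. Put $W^-=\{v-u>\tau\}$.

Let $s\in(0,1/2)$. Let $\rho$ be a smooth radial probability density supported in the $\delta$-ball of $E(\mathbf h)$, with profile independent of $\mathbf h$. On $\frac32B$ set
$$u_{\mathbf h}=\int_{E(\mathbf h)}u\circ e^\zeta\,\rho(\zeta)\,d\zeta,\qquad T_{\mathbf h}=dd^cu_{\mathbf h}.$$
We take $\delta$ so small that $|u_{\mathbf h}-u|\le s\tau$ on $B$ for all $\mathbf h$. Theorem A gives $T_{\mathbf h}^k\ge\mu$. Since the flows commute, derivatives along $E(\mathbf h)$ fall on $\rho$. Thus
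$$\pm\mathcal L_\zeta T_{\mathbf h}\le\|\zeta\|\,T'_{\mathbf h}\quad(\zeta\in E(\mathbf h)),\qquad T'_{\mathbf h}=\int(e^{\zeta'})^*T\,|\nabla\rho(\zeta')|\,d\zeta'.\tag{7}$$
The mass of $T'_{\mathbf h}$ is bounded in terms of $\delta$ alone.

The function $\max\big(u,(1-s)u_{\mathbf h}+sv\big)$ equals $u$ outside $W^+$. It therefore defines a current $S_{\mathbf h}$ of mass one on $\mathbf P^k$, with continuous potentials, such that
$$S_{\mathbf h}=T\text{ off }W^+,\qquad S_{\mathbf h}\ge(1-s)T_{\mathbf h}\text{ on }W^-,\qquad S_{\mathbf h}^k\ge(1-s)^k\mu.$$

The current $R_{j,\mathbf h}=d^{-(k-1)j}f^j_*S_{\mathbf h}$ also has mass one and continuous potentials. Off the critical values, it is locally the mean of the $d^{kj}$ currents $d^jh^*S_{\mathbf h}$, where $h$ runs over the inverse branches of $f^j$. By Theorem A, $R_{j,\mathbf h}^k\ge(1-s)^k\mu$. Hence $\|R_{j,\mathbf h}^k-\mu\|\le2ks$, and Theorem B gives
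$$R_{j,\mathbf h}\to T\ \text{ as }s\to0,\ \text{ uniformly in }j\text{ and }\mathbf h.\tag{8}$$

**Step 4: prescribing the recent past.** By Egorov's theorem there is a compact set $Y\subset\Sigma$ of positive measure, independent of $s$, on which:

- $\operatorname{dist}(\eta_0,E(\mathbf h))<\epsilon$;
- $\operatorname{diam}h_n(3B)\to0$ uniformly;
- the norm of $(h_n^*)^{-1}$ on $E(\mathbf h)$ tends to $0$ uniformly, along the $n$ for which $h_n$ has the form $a_{-t}\cdots a_{-1}$.

By the formula for $P(Y)$, we can shrink $Y$ so that all its histories share a branch $b$ of some order $l$, and $P(Y)\ge(1-\epsilon)d^{-kl}$.

For $n>l$, consider on $B$ the current
$$Q_n=d^l\,b^*\!\!\int R_{n-l,\mathbf h}\,\frac{dP}{\kappa}\ \ge\ \sum_{h\in Y_n}d^{-k(n-l)}\int d^nh^*S_{\mathbf h}\,\frac{dP}{\kappa}.\tag{9}$$
The right side is an integral over pairs $(h,\mathbf h)\in Y_n\times\Sigma$, of total weight at least $1-\epsilon$. Call a pair *outer* if $h(B)\cap W^+=\emptyset$. Call it *inner* if $h(B)\subset W^-$, so that $h\in\mathcal W_n$, and if $\mathbf hh\in Y$. Let $\alpha_n$ and $\beta_n$ be the weights of these two classes.

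The sets $h(B)$, $h\in Y_n$, are disjoint subsets of $f^{-(n-l)}(b(B))$, each of measure $d^{-k(n-l)}\mu(b(B))$. By mixing, the pairs with $h(B)$ inside a given Borel set $O$ have weight at most $\mu(O)+o(1)$. In particular, $\alpha_n\le1-\mu(W)+o(1)$.

For large $n$, a pair which is neither inner nor outer is of one of two kinds. Either $h(B)\subset\{|v-u|\le2\tau\}$, and such pairs weigh at most $\epsilon$. Or $h\in\mathcal W_n$ and $\mathbf hh\notin Y$, and by Lemma 2(3) such pairs weigh at most $\kappa^{-1}d^{kl}(d^{-kl}-P(Y))\le\epsilon/\kappa$. Therefore, with $C$ independent of $\epsilon$,
$$\alpha_n+\beta_n\ge1-C\epsilon,\qquad\beta_n\ge\mu(W)-C\epsilon.\tag{10}$$

Let $\overline T_n$ be the mean of $d^nh^*T_{\mathbf h}$ over the inner pairs. By (9) and Theorem A,
$$\alpha_nT+(1-s)\beta_n\overline T_n\le Q_n,\qquad\overline T_n\wedge T^{k-1}\ge\mu.\tag{11}$$
For an inner pair, $\eta_0$ is within $\epsilon$ of an element of $E(\mathbf hh)$. This element is $h^*\zeta$ with $\zeta\in E(\mathbf h)$, and $\|\zeta\|\to0$ uniformly as $n\to\infty$. By (1), the mean of $d^nh^*T'_{\mathbf h}$ has bounded mass as $n\to\infty$. So (7) gives, for each test form $\theta$ on $B$,
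$$|\langle\mathcal L_{\eta_0}\overline T_n,\theta\rangle|\le C_\theta\,\epsilon\,\|\overline T_n\|_{\operatorname{supp}\theta}+o(1).\tag{12}$$

**Step 5: passage to the limit.** Take cluster values as $n\to\infty$, then $s\to0$, then $\epsilon\to0$. By (8), the first two limits turn $Q_n$ into $d^lb^*T=T$. Wedging with $T^{k-1}$ is continuous on positive closed currents, because $T$ has continuous potentials. So (10), (11) and (12) yield a positive closed current $\overline T$ on $B$ with
$$\overline T\le T,\qquad\overline T\wedge T^{k-1}\ge\mu,\qquad\mathcal L_{\eta_0}\overline T=0.$$
Applying (6) to $T-\overline T$ gives $T=\overline T$ on $W$. Thus $\eta_0$ preserves $T$ on $W$, which is charged by $\mu$. ∎

## 6. An algebraicity criterion

We build a closed current and apply Siu's theorem. Currents were used for the same purpose in dimension one in [DFG].

**Proposition 3.** *Let $g$ be a product of $s$ endomorphisms of $\mathbf P^k$ of degree $d$, and let $\sigma:3B\to(\mathbf P^k)^s$ be holomorphic. Suppose there are $c>0$ and a finite set $\mathcal F$ of maps such that, for infinitely many $n$, at least $cd^{kn}$ inverse branches $h:3B\to B$ of $f^n$ satisfy $g^n\circ\sigma\circ h\in\mathcal F$. Then the Zariski closure of the graph of $\sigma$ has dimension $k$ and is preperiodic under $F=(f,g)$.*

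*Proof.* After decreasing $c$ and extracting, we may assume that $\mathcal F=\{\psi\}$. Let $\chi\ge0$ be a test function on $2B$ equal to $1$ on $B$. Put $\Phi_n=F^n\circ(\mathrm{id},\sigma)$ and
$$R_n(\theta)=d^{-kn}\int\chi\,\Phi_n^*\theta.$$
Let $\Omega_n$ be the pull-back by $\Phi_n$ of the product Fubini–Study form. The forms $d^{-n}\Omega_n$ have uniformly bounded local potentials. By CLN, the positive currents $R_n$ have bounded mass. By Cauchy–Schwarz and CLN,
$$\|dR_n\|\le Cd^{-kn}\Big(\int d\chi\wedge d^c\chi\wedge\Omega_n^{k-1}\Big)^{1/2}\Big(\int_{2B}\Omega_n^k\Big)^{1/2}=O(d^{-n/2}).$$

A cluster value is therefore a positive closed current of bidimension $(k,k)$. It dominates $c$ times the graph of $\psi$ over $B$. By Siu's theorem [Si], the set where its Lelong number is at least $c$ is algebraic, of dimension at most $k$. So the graph of $\psi$ has a $k$-dimensional Zariski closure $Z_\psi$.

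The finite map $F^n$ sends an open piece of the graph of $\sigma$ onto the graph of $\psi$. Hence the Zariski closure $Z_\sigma$ has dimension $k$, and $F^n(Z_\sigma)=Z_\psi$ for infinitely many $n$. ∎

## 7. Construction of the group

**Proposition 4.** *If a nonzero holomorphic vector field preserves $T$ on a connected open set meeting $J$, then $f$ is special.*

We show that the local symmetries of $T$ form a Lie group, and that a Poincaré map of $f$ is periodic under a lattice in this group. The cover $X$ is then built from torsion points.

*Proof.* **Step 1: the Poincaré map.** For $x\in J$, let $r(x)$ be the real dimension of the space of values at $x$ of germs of fields preserving $T$. Its maximum $r$ is positive and is attained on a relatively open subset of $J$. Choose $B$ by Lemma 2 so that $r(x)=r$ on $J\cap3B$.

Take $a\in\mathcal A$ and let $p\in J\cap B$ be its fixed point. Replace $f$ by $f^{n(a)}$, so that $p$ is a repelling fixed point. By Lemma 2(2), $f^n$ still has at least $cd^{kn}$ inverse branches $3B\to B$ for large $n$.

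The Poincaré–Dulac theorem gives a polynomial automorphism $\Lambda$ of $\mathbf C^k$ with only resonant terms, and a holomorphic map $\phi:\mathbf C^k\to\mathbf P^k$, invertible near $0$, with
$$\phi(0)=p,\qquad f\circ\phi=\phi\circ\Lambda.$$
For large $j$, the map $\iota=\Lambda^j\circ\phi^{-1}\circ a^j$ is a section of $\phi$ over $3B$. Put $\widetilde T=\phi^*T$ and $\widetilde J=\operatorname{supp}\widetilde T^k$. Maps preserving $\widetilde T$ will be called *isometries*, and fields preserving it *Killing fields*. Lemma 1, applied to the maps $\phi\circ\gamma$, gives:

$(*)$ *The isometric automorphisms $\gamma$ of $\mathbf C^k$ fixing $0$ have bounded Taylor coefficients of each order.*

Let $e^{w_i}>1$ be the moduli of the eigenvalues of $D\Lambda(0)$. Give $z^\beta\partial_i$ the weight $w_i-\langle\beta,w\rangle$, and let $V_s$ be the finite-dimensional space of fields of weight $s$. The weights are discrete and bounded above. Fields of weight at most $0$ vanish at $0$. The Lie algebra $\bigoplus_{s>0}V_s$ is that of a unipotent group of triangular automorphisms, so its flows are polynomial in time.

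The map $\Lambda$ commutes with the dilations $\delta_t=\operatorname{diag}(e^{tw_i})$. The coefficients of $(\delta_{-1}\Lambda)^n$ grow at most polynomially in $|n|$. In particular, the eigenvalues of $\Lambda_*$ on $V_s$ have modulus $e^s$.

**Step 2: the Killing fields.** Let $\mathfrak g_s$ be the space of Killing fields in $V_s$. We first show that the homogeneous components of a Killing germ $\xi$ at $0$ belong to these spaces.

Let $\xi_s$ be the component of highest weight, and suppose that $\xi_s\notin\mathfrak g_s$. The distance from $\Lambda_*^n\xi_s$ to $\mathfrak g_s$ is $e^{sn+o(n)}$, while $\Lambda_*^n(\xi-\xi_s)$ is exponentially smaller on compact sets. Subtract from $\Lambda_*^n\xi$ the element of $\mathfrak g_s$ nearest to $\Lambda^n_*\xi_s$, and normalize. Any limit is a nonzero Killing field in $V_s$ orthogonal to $\mathfrak g_s$, which is absurd. So $\xi_s\in\mathfrak g_s$, and we continue with $\xi-\xi_s$.

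Let $\mathfrak n=\bigoplus_{s>0}\mathfrak g_s$ and $N=\exp\mathfrak n$. By $(*)$, no nonzero element of $\mathfrak n$ vanishes at $0$. Hence $\dim\mathfrak n=r$. By the maximality of $r$, at each $z\in\widetilde J$ near $0$ every Killing field takes the same value as some element of $\mathfrak n$. Again by $(*)$, the group $K$ of isometric automorphisms commuting with the $\delta_t$ is compact. Its Lie algebra is $\mathfrak g_0$.

We claim:

$(**)$ *If a polynomial Killing field $\xi$ vanishes at $0$, and $\operatorname{ad}\xi$ induces a nilpotent endomorphism of $\mathfrak n$, then $\xi=0$.*

Indeed, $\mathbf R\xi+\mathfrak n$ is a nilpotent Lie algebra. Given $z\in\widetilde J$ near $0$, choose $\zeta\in\mathfrak n$ with $\zeta(z)=\xi(z)$. By the Campbell–Hausdorff formula, $e^{t\xi}e^{-t(\xi-\zeta)}$ is a polynomial curve in $N$. So $e^{t\xi}z$ is polynomial in $t$, of degree bounded independently of $z$. Some power of the derivation $\xi$ thus kills the coordinate functions on $\widetilde J$ near $0$, hence everywhere. The flow of $\xi$ is therefore polynomial in $(t,z)$, and $(*)$ forces $\xi=0$.

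In particular, $\mathfrak g_0$ acts faithfully on $\mathfrak n$. Suppose now that some $\mathfrak g_{-s}$ with $s>0$ is nonzero, and take $s$ minimal. By Lemma 3 of the appendix, $[\mathfrak g_s,\mathfrak g_{-s}]$ commutes with $\mathfrak n$, so it is zero. Every $\xi\in\mathfrak g_{-s}$ then normalizes $\mathfrak n$ and lowers weights. This contradicts $(**)$.

Thus the Killing germs at $0$ form the finite-dimensional algebra $\mathfrak g=\mathfrak n\oplus\mathfrak g_0$, whose nilradical is $\mathfrak n$. It is the Lie algebra of $I=N\rtimes K$. This group is normalized by $\Lambda$, and is closed in a space of polynomial maps of bounded degree.

**Step 3: isometries close to the identity.** We show that, at any $z\in\widetilde J$, the Killing germs are the elements of $\mathfrak g$, and that isometries $\gamma_j$ converging to $\mathrm{id}$ near $z$ belong to $I$ for large $j$.

Assume first that $z=0$. Let $D$ be a small ball around $0$, and let $\Lambda_1$ be an iterate of $\Lambda$ with $\Lambda_1^{-1}(\overline D)\subset D$. For an isometry $\gamma$ on $D$, put
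$$\Delta(\gamma)=\inf_{g\in I}\sup_D|g\circ\gamma-\mathrm{id}|.$$
Then $\Delta(\Lambda_1\gamma\Lambda_1^{-1})=o(\Delta(\gamma))$ as $\Delta(\gamma)\to0$. To see this, suppose that $\epsilon_j=\sup_D|g_j\gamma_j-\mathrm{id}|\to0$. Along a subsequence, $(g_j\gamma_j-\mathrm{id})/\epsilon_j$ tends to a Killing field $\xi\in\mathfrak g$. So $e^{-\epsilon_j\xi}g_j\gamma_j-\mathrm{id}=o(\epsilon_j)$ on $\Lambda_1^{-1}(D)$, which gives the estimate.

If $\Delta(\gamma)$ is small, $\Delta(\Lambda_1^n\gamma\Lambda_1^{-n})$ therefore decays faster than any exponential. By Cauchy's estimates, there are $g_n\in I$ such that every Taylor coefficient of $g_n\gamma-\mathrm{id}$ tends to $0$. Since $I$ is closed, $\gamma\in I$.

Now let $V$ be a connected neighbourhood of any $z\in\widetilde J$. For suitable $j$ and $w\in\mathcal W$, the germ $\Lambda^j\circ\iota\circ w\circ\phi$ sends $0$ into $V$. It multiplies $\widetilde T$ by a constant. It thus embeds the Killing fields on $V$ into $\mathfrak g$, and for reasons of dimension these fields are exactly the elements of $\mathfrak g$. Conjugating by the same germ gives the assertion on isometries.

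**Step 4: the periods.** The group $\Gamma=\{\gamma\in I:\phi\circ\gamma=\phi\}$ is discrete. Let us show that it is cocompact.

Given $g_j\in I$, Lemma 1 lets us assume that $\phi\circ g_j\to\psi$, with $\psi^*T=\widetilde T$. The map $\psi$ is invertible near some point of $\widetilde J$. There, $\gamma_j=\psi^{-1}\circ\phi\circ g_j$ is an isometry tending to $\mathrm{id}$. By Step 3, $\gamma_j\in I$ for large $j$, and $\phi\circ g_j\gamma_j^{-1}=\psi$. So the coset $\Gamma g_j\gamma_j^{-1}$ is eventually constant, and $\Gamma g_j$ converges.

Auslander's theorem [Au] states that a cocompact lattice in $N\rtimes C$, with $C\subset\operatorname{Aut}N$ compact, meets $N$ in a cocompact lattice. The kernel of $K\to\operatorname{Aut}N$ is finite, so $\Gamma\cap N$ is a lattice in $N$. By Malcev's theorem, it meets the centre of $N$ in a lattice. If $\mathfrak z\ne0$ denotes the centre of $\mathfrak n$, then
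$$\Pi=\{\zeta\in\mathfrak z:\phi\circ e^\zeta=\phi\}$$
is a lattice in $\mathfrak z$. The functional equation gives $\Lambda_*\Pi\subset\Pi$.

**Step 5: monodromy.** A *deck germ* is a biholomorphic germ $\beta$ at a point of $\widetilde J$ with $\phi\circ\beta=\phi$. By Step 3, it induces an automorphism $\beta_*$ of $\mathfrak g$. This automorphism preserves the nilradical $\mathfrak n$ and its centre $\mathfrak z$. By analytic continuation in $t$,
$$\phi\circ e^{t\beta_*\zeta}\circ\beta=\phi\circ e^{t\zeta}\qquad(\zeta\in\mathfrak z,\ t\in\mathbf C).\tag{13}$$
So the maps $\beta_*|_{\mathfrak z}$ generate a subgroup $M$ of $GL(\Pi)$. Moreover, $\Lambda_*M\Lambda_*^{-1}\subset M$.

Write $\widetilde T=dd^cu$ and set
$$\mathcal N(\zeta,z)=\frac1{2\pi}\int_0^{2\pi}u\big(\exp(e^{i\theta}\zeta)z\big)\,d\theta-u(z).$$
This function is continuous. By Jensen's formula, it depends only on the pull-back of $T$ by the disc $t\mapsto\phi(e^{t\zeta}z)$. Hence
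$$\mathcal N(\beta_*\zeta,\beta z)=\mathcal N(\zeta,z),\qquad\mathcal N(\Lambda_*\zeta,\Lambda z)=d\,\mathcal N(\zeta,z).$$
Also $\mathcal N(\zeta,0)>0$ for $\zeta\ne0$. Otherwise the discs $t\mapsto\phi(e^{t\Lambda_*^n\zeta}0)$, $|t|<1$, would form a normal family by Lemma 1, although their derivatives at $0$ are unbounded.

Write a large $\zeta$ as $\Lambda_*^n\zeta'$, with $\zeta'$ in a fixed compact subset of $\mathfrak z\setminus\{0\}$. Then $\mathcal N(\zeta,z)=d^n\mathcal N(\zeta',\Lambda^{-n}z)$. Thus $\mathcal N(\zeta,0)$ grows at least like a positive power of $|\zeta|$, and $\mathcal N(\zeta,z)\sim\mathcal N(\zeta,0)$ as $\zeta\to\infty$. It follows that $\mathcal N(A\zeta,0)\sim\mathcal N(\zeta,0)$ for every $A\in M$. No orbit $A^n\zeta$ can then grow exponentially.

By Kronecker's theorem, all eigenvalues of elements of $M$ are roots of unity. The finite index subgroup $M_0=\{A\equiv\mathrm{id}\bmod3\}$ is therefore unipotent. By Kolchin's theorem, its fixed space $\mathfrak a$ is nonzero. This space is rational with respect to $\Pi$, and consists exactly of the vectors with finite $M$-orbit. So it is invariant under $M$ and $\Lambda_*$, and $M$ acts on it through a finite group, of order $m_0$ say.

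**Step 6: the finite cover.** Let $\mathbf T=\mathfrak a/(\Pi\cap\mathfrak a)$. Fix a prime $\ell$ not dividing $\det(\Lambda_*|_{\mathfrak a})$, and let $q$ be a power of $\ell$. Then $\Lambda_*$ permutes the $q$-torsion subgroup $\mathbf T[q]$. Define
$$\Psi_q(z)=\big(\phi(e^tz)\big)_{t\in\mathbf T[q]}.$$
Let $Z_q$ be the Zariski closure of its image, with coordinate projections $\pi_t$ to $\mathbf P^k$.

Put $\sigma_t=\phi\circ e^t\circ\iota$. If $h:3B\to B$ is an inverse branch of $f^n$, then $\beta=\Lambda^n\circ\iota\circ h\circ\phi$ is a deck germ at $0$. By (13),
$$f^n\circ\sigma_t\circ h=\sigma_{t'},\qquad t'=\beta_*^{-1}\Lambda_*^nt\in\mathbf T[q].$$
Proposition 3, applied to $(\sigma_t)_{t\ne0}$, gives $\dim Z_q=k$.

The formula $F(x)_t=f(x_{\Lambda_*^{-1}t})$ defines an endomorphism of $Z_q$ with $F\circ\Psi_q=\Psi_q\circ\Lambda$ and $\pi_0\circ F=f\circ\pi_0$. Apply Theorem C on a resolution of $Z_q$. The set $\Psi_q(\mathbf C^k)$ is forward invariant and contains an open set charged by $\pi_0^*\mu$. So its complement is pluripolar. This has two consequences.

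First, $\pi_t^*T=\pi_0^*T$ on the resolution, since both currents have continuous potentials and they agree off a closed pluripolar set. The bundles $\pi_t^*\mathcal O(1)$ are thus numerically equivalent on $Z_q$. Their product is ample, so each is ample and $\pi_0$ is finite.

Second, $\deg\pi_0\le m_0$. Indeed, the critical values of $\phi$ lie in the postcritical set of $f$, which is pluripolar. So for $\mu$-almost every $x\in B$, the fibre $\pi_0^{-1}(x)$ consists of $\deg\pi_0$ points, each of the form $\Psi_q(\beta(\iota x))$ for a deck germ $\beta$. By (13), such a point depends only on $\beta_*|_{\mathfrak a}$.

The finite projections $Z_{\ell q}\to Z_q$ are therefore birational for large $q$. These varieties have a common normalization $X$, with a finite map $\pi$ induced by $\pi_0$ and an endomorphism $f'$ induced by $F$. The group $\mathbf T[\ell^\infty]$ acts faithfully on $X$ by permuting coordinates. It preserves the numerical class of $\pi^*\mathcal O(1)$, and $f'\circ t=(\Lambda_*t)\circ f'$.

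The automorphisms preserving an ample class form an algebraic group. Let $G$ be the Zariski closure of $\mathbf T[\ell^\infty]$ in it. As $\mathbf T[\ell^\infty]$ is infinite, abelian and divisible, $G$ is connected, commutative and of positive dimension. The algebraic subgroup $\{(t,t')\in G^2:f'\circ t=t'\circ f'\}$ projects bijectively onto the first factor. It is thus the graph of an endomorphism $\alpha$.

Finally, let $V$ be the maximal vector subgroup of $G$. The map $f'$ sends a general $V$-orbit to a general $V$-orbit by an affine map with finite fibres, hence with degree $1$. The closures of general orbits have the same degree for $\pi^*\mathcal O(1)$, and $f'^*$ multiplies this class by $d$. So $d^{\dim V\cdot x}=1$ for general $x$. By faithfulness $V=0$, and $G$ is semi-abelian. ∎

## 8. Proofs of the main results

*Proof of Theorem 1.* We first record a discreteness property of non-special maps.

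(D) *If $\psi_j\to\psi$ on a connected open set meeting $J$, and $\psi_j^*\mu_g\to c\mu$ in total variation with $c>0$, then $\psi_j=\psi$ for large $j$.*

Indeed, $\psi^*\mu_g=c\mu$, so $\psi$ is invertible near some point of $J$. There $\gamma_j=\psi^{-1}\circ\psi_j$ tends to $\mathrm{id}$, and $\gamma_j^*\mu=c^{-1}\psi_j^*\mu_g$ tends to $\mu$ in total variation. If infinitely many $\gamma_j$ differed from $\mathrm{id}$, Propositions 1, 2 and 4 would make $f$ special.

By (D), the maps $g^{m(n)}\circ\sigma\circ h$, $h\in\mathcal H_n$, of Theorem 3 form a finite set. One of them, say $\psi$, occurs for infinitely many $n$, and so satisfies $\psi^*\mu_g=c\mu$.

Apply the same conclusion to $\psi$ in place of $\sigma$. The new renormalized maps pull $\mu_g$ back to $c\,d_g^{km(n)}d^{-kn}\mu$. Since they are finite in number, $d^a=d_g^b$ for some $a,b\ge1$.

Replace $f,g$ by $f^a,g^b$ and apply the conclusion to $\sigma$ once more. Now $n-m(n)$ is a nonnegative constant, so the maps $g^n\circ\sigma\circ h$ also form a finite set. By Proposition 3, the Zariski closure $Z$ of the graph of $\sigma$ has dimension $k$ and is preperiodic under $F=(f,g)$.

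Some image $Z'=F^n(Z)$ is periodic, and it dominates both factors. By Theorem C, the pull-backs of $\mu_f$ and $\mu_g$ to a resolution of $Z'$ are proportional. Pulling back by $F^n\circ(\mathrm{id},\sigma)$, we find that $\sigma^*\mu_g$ is a constant multiple of $\mu_f$ off a proper analytic subset of $U$. Neither measure charges that subset. ∎

*Proof of Theorem 2.* $1\Rightarrow2$. The maximal compact subgroup $G_c$ of $G$ is a real torus of positive dimension, and $\alpha(G_c)\subset G_c$. Work on an equivariant resolution of $X$. For $t\in G_c$, write $t^*\pi^*T-\pi^*T=dd^c\rho_t$, with $\rho_t$ continuous and uniformly bounded. The function $d^n\rho_t-\rho_{\alpha(t)}\circ f'$ is bounded and pluriharmonic on a Zariski open set, hence constant. Taking the supremum over $t$ of the oscillations shows that every $\rho_t$ is constant. So $G_c$ preserves $\pi^*T$. Near a point of $J$ outside the branch locus of $\pi$, a one-parameter subgroup gives the required field.

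$2\Rightarrow3$. Take the maps $e^{t\xi}$ for small real $t$.

$3\Rightarrow1$. If $f$ is not special, Theorem 1 shows that each of these maps satisfies $\gamma^*\mu=c_\gamma\mu$ with $c_\gamma>0$. As there are uncountably many, one of them is the limit of a sequence of others. The constants then converge as well, which contradicts (D). ∎

*Proof of Corollary 1.* $1\Rightarrow2$. Choose $A$ with $\mu_f(A)>0$ on which $\nu$ and $\mu_f$ are equivalent. By recurrence, $A'=A\cap g^{-m}(A)$ has positive measure for some $m\ge1$. If $E\subset A'$ and $\mu_f(E)>0$, then $\nu(g^mE)\ge\nu(E)>0$, so $\mu_f(g^mE)>0$. Hence $g^{m*}\mu_f\not\perp\mu_f$.

Theorem 1, for the pair $(f,f)$ and $\sigma=g^m$ on $U=\mathbf P^k$, gives $g^{m*}\mu_f=d_g^{km}\mu_f$. By Theorem B, $g^{m*}T_f=d_g^mT_f$. Since $T_f$ has bounded potentials, $T_f=T_g$.

The implication $2\Rightarrow1$ is trivial, and $2\Rightarrow3$ is Theorem 1 for $\sigma=\mathrm{id}$. The last paragraph of its proof gives $3\Rightarrow2$. ∎

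*Proof of Corollary 2.* Choose a Zariski generic sequence in $Z$ along which $\hat h_f+\hat h_g\to0$. For integers $i,j\ge1$, the height $i\hat h_f+j\hat h_g$ comes from an ample semipositive adelic line bundle. It is nonnegative and has essential minimum $0$ on $Z$. By Zhang's inequalities [ZhS], $Z$ has height $0$.

By Yuan's theorem [Yu], the Galois orbits of the sequence equidistribute to the normalization of $(i\pi_1^*T_f+j\pi_2^*T_g)^k\wedge[Z]$. This probability measure is thus independent of $(i,j)$. Letting $i/j$ tend to $0$ and to $\infty$ shows that $\pi_1^*\mu_f$ and $\pi_2^*\mu_g$ are proportional on $Z$. Apply Theorem 1 to a local branch of $Z$ at a point of $J$. ∎

**Remark 1.** Theorem 1 fails for every special $f$, with $g=f$ and $\sigma=e^{t\xi}$, where $\xi$ is given by Theorem 2. Indeed, a preperiodic correspondence sends all periodic points outside a proper algebraic set to preperiodic points. For a periodic point $x$ with $\xi(x)\ne0$, the point $e^{t\xi}x$ is preperiodic for only countably many $t$. Periodic points are countable and dense in $J$, so only countably many $t$ satisfy the conclusion.

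**Remark 2.** If $f$ is special, every periodic point outside a proper algebraic set has an algebraic multiplier, coming from the action of $\alpha$ on the Lie algebra of $G$. For instance, $(z_1^d+c,\dots,z_k^d+c)$ is not special when $c$ is transcendental.

## 9. Appendix

### 9.1 Construction of the inverse branches

The argument is a version of the nested set constructions of Rivera-Letelier and Pinheiro (see [Pi]).

*Proof of Lemma 2.* Let $(\hat f,\hat\mu)$ be the natural extension of $(f,\mu)$. By Briend–Duval (see [BeD, Lemme 1]), there is $\theta<1$ with the following property. Almost every orbit $\hat x$ belongs to some set $\widehat X(r_0,C)$ of orbits whose inverse branches $h_n$ exist on $B(x_0,r_0)$ and satisfy $\mathrm{Lip}\,h_n\le C\theta^n$.

Fix such a set meeting $\{x_0\in A\}$ in positive measure. Project the restriction of $\hat\mu$ to this intersection, and choose a non-periodic point $o\in U$ in the support of the projection. Take $N$ large, then $\rho$ so small that $B(o,6\rho)\Subset U$ is disjoint from its first $N$ images.

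Consider an orbit of the intersection with $x_0\in B(o,\rho)$. The radii $r\in[\rho,2\rho]$ for which some $h_n(B(o,6\rho))$, $n>N$, meets $\partial B(o,r)$ form a set of length $O(\rho\theta^N)<\rho/2$. By Fubini's theorem, one radius $r$ avoids this for a set of orbits of positive measure. For $B=B(o,r)$, all their branches are admissible.

Identify $B\times\Sigma$ with the set of orbits with $x_0\in B$ which follow a history. Since $\mu(h(E))=d^{-kn(h)}\mu(E)$, the restriction of $\hat\mu$ to this set is $\mu\otimes P$. Hence $\kappa>0$.

If $h'$ is admissible and $h\in\mathcal W$, then $h'\circ h$ is admissible. Consequently, $\hat f^n(x,\mathbf h)$ lies in $B\times\Sigma$ if and only if $x\in h(B)$ for some $h\in\mathcal W_n$, and it then equals $(f^nx,\mathbf hh)$. Mixing of $\hat\mu$ gives assertion 2, and invariance gives the formula for $P(Yh)$.

Suppose that $h,h'\in\mathcal W$ are distinct, that $n(h')\le n(h)$, and that $h(B)$ meets $h'(B)$. Then $n(h')<n(h)$, the branch $h''=f^{n(h')}\circ h$ belongs to $\mathcal W$, and $h=h'\circ h''$. So $\mathcal W$ is freely generated by the set $\mathcal A$ of its indecomposable elements, and the sets $a(B)$ are disjoint. The first return time to $B\times\Sigma$ equals $n(a)$ on $a(B)\times\Sigma$. Poincaré recurrence and Kac's formula give assertion 1.

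The first return map is invertible, so the sets $\Sigma a$ partition almost all of $\Sigma$. Iterating gives the coding by independent letters.

Finally, $\operatorname{diam}(a_{-t}\cdots a_{-1})(3B)\le6\cdot2^{-t}$. By recurrence for the first return map, the corresponding backward iterates of almost every orbit lie infinitely often in one set $\widehat X(r_0,C)$. After such a visit with $t$ large, the diameters of $h_n(3B)$ tend to $0$ exponentially. ∎

### 9.2 A lemma on graded Lie algebras

The next statement is a variant of Morimoto's theorem [Mo] on the first prolongation of a sub-Riemannian symbol.

**Lemma 3.** *Let $\bigoplus_{a\in\mathbf R}\mathfrak g_a$ be a graded real Lie algebra whose pieces are finite-dimensional and vanish for large $a$. Suppose that each piece has an inner product for which $\operatorname{ad}\mathfrak g_0$ is skew-symmetric. Let $s>0$ be such that $\mathfrak g_a=0$ for $-s<a<0$. Then $[\mathfrak g_s,\mathfrak g_{-s}]$ commutes with every $\mathfrak g_a$, $a>0$.*

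*Proof.* Fix $\xi\in\mathfrak g_{-s}$ and put $X=\operatorname{ad}\xi$. For $\zeta\in\mathfrak g_s$, put $Z=\operatorname{ad}\zeta$ and $A_\zeta=ZX-XZ$. Write $\operatorname{tr}_a$ and $\|\cdot\|_a$ for the trace and the Hilbert–Schmidt norm on $\mathfrak g_a$.

Since $A_\zeta$ is skew-symmetric, $0=\operatorname{tr}_aA_\zeta=\operatorname{tr}_a(ZX)-\operatorname{tr}_{a+s}(ZX)$. Hence $\operatorname{tr}_a(ZX)=0$ for all $a$ and all $\zeta\in\mathfrak g_s$. This applies in particular with $[A_\zeta,Z]\in\operatorname{ad}\mathfrak g_s$ in place of $Z$. Setting $c_a(\zeta)=\operatorname{tr}_a(A_\zeta ZX)$, we obtain
$$\operatorname{tr}_a(A_\zeta^2)=c_a(\zeta)-\operatorname{tr}_{a+s}(ZA_\zeta X)=c_a(\zeta)-c_{a+s}(\zeta).$$
Therefore
$$c_a(\zeta)=-\sum_{m\ge0}\|A_\zeta\|_{a+ms}^2.\tag{14}$$

If $0<a<s$, then $X$ vanishes on $\mathfrak g_a$. So $A_\zeta$ vanishes on all the spaces $\mathfrak g_{a+ms}$, $m\ge0$.

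For $a=s$, take an orthonormal basis $(e_i)$ of $\mathfrak g_s$ and put $v_{ij}=A_{e_i}e_j$. Direct computation gives $c_s(e_j)=-\sum_i\langle v_{ij},v_{ji}\rangle$. Summing (14) over $j$,
$$\sum_{i,j}\langle v_{ij},v_{ji}\rangle=\sum_{i,j}|v_{ij}|^2+\sum_j\sum_{m\ge2}\|A_{e_j}\|_{ms}^2.$$
By Cauchy–Schwarz, the last sum vanishes and $v_{ij}=v_{ji}$. The tensor $\langle v_{ij},e_l\rangle$ is then symmetric in $(i,j)$ and skew-symmetric in $(j,l)$, so it is zero. ∎
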